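\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\scp}[2]{\left\langle #1, #2 \right\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\step}[2]{\par\smallskip\noindent\textit{Step #1: #2.} }

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Energy minimisers of prescribed homotopy class for polyharmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

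\begin{abstract}
We study the extrinsic polyharmonic energy of order $m \ge 2$ for maps from a $2m$-dimensional domain into a sphere. Minimising sequences may lose topology by forming bubbles, and the known general existence theorems require that $\pi_{2m}$ of the target vanishes. We show that bubbles attract each other, in contrast to the case of harmonic maps. As a result, every homotopy class contains a minimiser in three situations: on $\R^{2m}$, for any non-constant Dirichlet data, and on any closed manifold whose scalar curvature is positive somewhere. We also prove non-existence results, which show that the conditions on the data and on the curvature cannot be omitted.
\end{abstract}

\section{Introduction}

This paper is about a basic question of the geometric calculus of variations: can a given map between manifolds be deformed into one of least energy? We consider the higher order versions of the Dirichlet energy in their critical dimension. Here the direct method may fail, because the energy can concentrate at points.

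\subsection{The functional}

Let $m \ge 2$ and $n = 2m$. Let $(M,g)$ be a compact, connected, oriented Riemannian $n$-manifold with a smooth, possibly empty boundary, and let $N \subset \R^\ell$ be a closed submanifold. Write $D^k = \Delta^{k/2}$ for even $k$ and $D^k = \nabla \Delta^{(k-1)/2}$ for odd $k$. The functional is
\[
E(u) = \int_M |D^m u|^2 \, d\mathrm{vol}_g, \qquad u \in W^{m,2}(M;N).
\]
Its critical points are the (extrinsic) polyharmonic maps, called biharmonic if $m = 2$. If $\partial M \ne \emptyset$, we fix $f \in C^\infty(M;N)$ and call $u$ \emph{admissible} if $u - f \in W_0^{m,2}(M;\R^\ell)$. If $M$ is closed, all maps are admissible. Identifying $\Ss^n$ with $\R^n \cup \{\infty\}$ by stereographic projection, we also consider
\[
E_*(v) = \int_{\R^n} |D^m v|^2 \, dx, \qquad v \in W^{m,2}(\Ss^n;N).
\]

The targets of main interest are the unit spheres $\Ss^k$ with $k \ge 2$. We only need the following property, which is assumed throughout.
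\begin{quote}
$N$ is a simply connected orbit of a compact, connected group $G \subset \SO(\ell)$, and the stabiliser $G_p$ of $p \in N$ acts irreducibly on $T_pN$.
\end{quote}
Further examples are the complex projective spaces and Grassmannians, as sets of orthogonal projections, and the matrix groups $\mathrm{SU}(k)$.

\subsection{Homotopy classes}

An admissible map $u$ has a homotopy class $[u]$, taken relative to $\partial M$ if there is a boundary (see Section \ref{sect:classes}). Likewise, a map $v$ on $\Ss^n$ has a class $[v] \in \pi_n(N)$. Inserting a representative of $\beta \in \pi_n(N)$ into a small ball turns a class $\xi$ on $M$ into a class $\xi + \beta$. This defines a group action. We set
\[
\E(\xi) = \inf_{[u] = \xi} E(u), \qquad \E_*(\beta) = \inf_{[v] = \beta} E_*(v).
\]
If $M$ is closed, we write $0$ for the class of the constant maps and call the classes $0 + \beta$ \emph{spherical}. For $N = \Ss^n$, the classes are given by the degree and are all spherical.

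\subsection{Polyharmonic maps in a given class}

Suppose that $M$ is closed and $\pi_n(N) = 0$. Then every class contains a minimiser. For $m = 1$ this is classical \cite{SaU}; it was proved by Wang \cite{Wang} for $m = 2$ and by He, Jiang, and Lin \cite{HJL} for all $m$. These theorems hold for arbitrary closed targets, but the hypothesis on $\pi_n(N)$ excludes $\Ss^n$ and, for $n = 4$, also $\Ss^2$ and $\Ss^3$.

Much less is known if $\pi_n(N) \ne 0$. It is shown in \cite{HJL} that concentration of energy produces a non-constant polyharmonic map on $\R^n$. For $m = 2$ and $N = \Ss^4$, Angelsberg \cite{Ang} found a homotopically non-trivial critical point on $\R^4$, and minimisers in two classes on a ball for certain boundary data. Cooper \cite{Coo} constructed equivariant critical points on a ball that wind around $\Ss^4$ many times.

For $m = 1$, the obstruction is real. No harmonic map from a torus to $\Ss^2$ has degree $1$, whatever the metric \cite{EW}. Moreover, there are non-constant data on a disk for which only finitely many classes contain a minimiser \cite{BC}.

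\subsection{Objective of the paper}

We want to decide whether $\E(\xi)$ is attained when bubbles are possible. The guiding idea comes from the work of Ignat and Moser \cite{IM} on N\'eel walls. They show that suitable profiles attract each other through their tails, and that the gain in energy exceeds the cost of cutting the tails off. The least energy is then strictly subadditive, so a minimising sequence cannot split. We carry this out for bubbles, which separate in scale rather than in position.

\subsection{Main results}

\begin{theorem}[Existence on closed manifolds] \label{thm:closed}
Suppose that $M$ is closed. Then $\E(\xi)$ is attained for every class $\xi$ that is not spherical. If the scalar curvature of $M$ is positive at some point, then $\E(\xi)$ is attained for every class $\xi$.
\end{theorem}

The following special case may be compared with the theorem of Eells and Wood \cite{EW} quoted above.

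\begin{corollary}
If $M$ is closed and its scalar curvature is positive somewhere, then there is a minimising polyharmonic map $M \to \Ss^n$ of every degree.
\end{corollary}

\begin{theorem}[Existence for the Dirichlet problem] \label{thm:Dirichlet}
Suppose that $\partial M \ne \emptyset$ and that no constant map is admissible. Then $\E(\xi)$ is attained for every class $\xi$ relative to $\partial M$.
\end{theorem}

\begin{theorem}[Existence in the whole space] \label{thm:entire}
The infimum $\E_*(\beta)$ is attained for every $\beta \in \pi_n(N)$. If $\beta, \beta' \ne 0$, then
\[
\E_*(\beta + \beta') < \E_*(\beta) + \E_*(\beta').
\]
\end{theorem}

The hypotheses on the curvature and on the data cannot be dropped.

\begin{theorem}[Non-existence] \label{thm:non-existence}
\begin{enumerate}
\item[(i)] Let $m = 2$, $N = \Ss^4$, and $d \in \Z \setminus \{0\}$. There exists a closed, oriented hyperbolic $4$-manifold on which $E$ does \emph{not} attain its infimum among the maps of degree $d$.
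\item[(ii)] If $M$ is a Euclidean ball and $f$ is constant, then $\E(\xi)$ is attained only for $\xi = [f]$.
\end{enumerate}
\end{theorem}

These results do not decide the spherical classes for each individual metric with $\Scal \le 0$. In particular, they leave flat tori open.

The existence proofs take place in $W^{m,2}$ and use no regularity theory. For the interior smoothness of the minimisers, see \cite{CWY, GS, HJL}.

\subsection{Scaling}

Near a typical point, a map looks like $p + Xx$ for a linear map $X$. A bubble of size $r^2$ has a tail of the form $p + r^2 Yx/|x|^2$. The two have comparable amplitudes where $|x| \sim r$. We superpose them in the annulus $r/L < |x| < Lr$. Cutting them off costs $O(r^2/L^2)$, while their interaction contributes $-2\kappa r^2 \scp{X}{Y}$ for a constant $\kappa > 0$.

In \cite{IM}, the sign of the interaction is determined by the signs of the pieces. Here we obtain the right sign by rotating the bubble. This is always possible in dimensions $n \ge 3$, but it fails for holomorphic maps in dimension $2$. If the background is constant, then the bubble interacts with the curvature instead.

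\subsection{Relation to other problems}

The insertion of a bubble at a point where the gradient does not vanish goes back to Brezis and Coron \cite{BC} and Jost \cite{Jost}. Rotations have been used to fix the sign of an interaction for Yang--Mills fields \cite{Tau}, Willmore surfaces \cite{BK}, and Skyrmions \cite{MSS}. Our use of the scalar curvature follows Aubin's test function method \cite{Aub}. The decomposition of minimising sequences is modelled on that of Duzaar and Kuwert \cite{DK} for the $n$-energy. For fractional energies, Mazowiecka and Schikorra \cite{MS} obtain minimisers in a generating set of $\pi_n(N)$.

\section{Preliminaries}

\subsection{Representations of the energy}

The conformal covariance of $(-\Delta)^m$ (see \cite{Bec}) gives
\[
E_*(v) = \int_{\Ss^n} v \cdot \prod_{j=0}^{m-1} \bigl(-\Delta + j(n-1-j)\bigr) v = \sum_{k=1}^m c_k \int_{\Ss^n} |D^k v|^2,
\]
where $c_m = 1$ and $c_k > 0$. In particular, $E_*$ is invariant under M\"obius transformations, and $\|\nabla v\|_{L^n}^2 \le C E_*(v)$.

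In order to treat both functionals at once, we allow
\begin{equation} \label{eqn:general}
E(u) = \sum_{k=1}^m c_k \int_M |D^k u|^2 \, d\mathrm{vol}_g, \qquad c_m = 1, \quad c_k \ge 0,
\end{equation}
in all results up to and including Proposition \ref{prop:attraction}. Such a functional is weakly lower semicontinuous. By G\aa rding's inequality, admissible maps of bounded energy are bounded in $W^{m,2}$. The Sobolev inequality then bounds $\nabla^k u$ in $L^{n/k}$ for $1 \le k \le m$.

In a chart, $e(u)$ denotes the density of \eqref{eqn:general} with respect to $dx$, and $e_0(u) = |D^m u|^2$ denotes the Euclidean density. We fix a smooth, compactly supported map $\Pi \colon \R^\ell \to \R^\ell$ that coincides with the nearest point projection in a tubular neighbourhood of $N$.

\subsection{Homotopy classes of Sobolev maps} \label{sect:classes}

If $\partial M \ne \emptyset$, we attach a collar to $M$, extend $g$ and $f$ smoothly, and extend all admissible maps by $f$. The classes relative to $\partial M$ correspond bijectively to those relative to the new boundary.

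Let $u_\rho(x)$ be the mean of $u$ over $B_\rho(x)$, or, if there is a boundary, $f(x)$ plus the mean of $u - f$. The Poincar\'e inequality gives
\[
\dist(u_\rho(x), N) \le C\|\nabla u\|_{L^n(B_\rho(x))} + C\rho.
\]
Hence $\Pi \circ u_\rho$ is a continuous map into $N$ for small $\rho$, and $[u]$ is defined as its class. We use the following standard consequences of this construction \cite{ScU, BN}.

\begin{itemize}
\item[(T1)] The class is constant along continuous paths of admissible maps in $W^{m,2}$.
\item[(T2)] There is $\eps_0 > 0$ with the following property, on $M$ as well as on $\Ss^n$. Suppose that $u_j \rightharpoonup u$ weakly in $W^{m,2}$ and that for some $\rho > 0$, we have $\int_{B_\rho(x)} |\nabla u_j|^n \le \eps_0$ for all $x$ and all large $j$. Then $[u_j] = [u]$ for large $j$. Moreover, a map on $\Ss^n$ with $\int |\nabla v|^n \le \eps_0$ has the class $0$.
\item[(T3)] Let $u, w$ be admissible and $v \in W^{m,2}(\Ss^n;N)$. Suppose that, in an oriented chart, $w = v$ in $B_a$ and $w = u$ outside $B_b$, where $a < b$. Suppose that one small geodesic ball in $N$ contains the values of $u$ near $\overline{B}_b$, of $w$ near $\overline{B}_b \setminus B_a$, and of $v$ near $\Ss^n \setminus B_a$. Then $[w] = [u] + [v]$.
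\end{itemize}

We also fix $c_0 > 0$ such that
\begin{equation} \label{eqn:gap}
\int_{\R^n} |\nabla v|^n \, dx \ge \frac{\eps_0}{2} \quad \Longrightarrow \quad E_*(v) \ge c_0.
\end{equation}

\section{Decay estimates}

The errors in our constructions will be measured by
\[
H(w) = \sum_{k=1}^m |x|^{2k-n} |\nabla^k w|^2.
\]
The measure $H(w) \, dx$ is invariant under dilations. Since $m - k < n/2$ for $k \ge 1$, Hardy's inequality gives
\begin{equation} \label{eqn:Hardy}
\int_{B_1} H(w) \, dx \le C\|w\|_{W^{m,2}(B_1)}^2.
\end{equation}

\subsection{The tail of a bubble}

We say that $u$ is \emph{differentiable} at $x_0$ if, in coordinates centred at $x_0$,
\begin{equation} \label{eqn:differentiable}
\frac{u(rx) - p}{r} \to Xx \quad \text{in } W_\loc^{m,2}(\R^n) \text{ as } r \to 0,
\end{equation}
for some $p \in N$ and some linear map $X$. This does not depend on the coordinates. The range of $X$ lies in $T_pN$, because $u$ takes values in $N$.

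Every $u \in W^{m,2}$ is differentiable almost everywhere, with $X = du(x_0)$. Indeed, convergence in $W_\loc^{1,2}$ holds at almost every point \cite[Section 6.1]{EG}. For $k \ge 2$, the $k$-th derivative of the quotient in \eqref{eqn:differentiable} is $r^{k-1} (\nabla^k u)(rx)$, which tends to $0$ in $L_\loc^2$ at every Lebesgue point of $|\nabla^k u|^2$.

Let $\iota(x) = x/|x|^2$. We say that a map $v$ on $\Ss^n$ has the \emph{tail} $(p,Y)$ if $v \circ \iota$ is differentiable at $0$ with value $p$ and differential $Y$. We write
\[
K_Y(x) = \frac{Yx}{|x|^2}.
\]

\begin{lemma} \label{lem:tail}
Let $p \in N$ and let $v \in W^{m,2}(\Ss^n;N)$ be non-constant. Without changing $[v]$ or $E_*(v)$, we may assume that $v$ has a tail $(p,Y)$ with $Y \ne 0$. We may further replace $Y$ by $\tau YQ$ for any $\tau \in G_p$ and $Q \in \SO(n)$. We then have
\begin{equation} \label{eqn:tail}
\frac{v(x/r) - p}{r} \to K_Y(x) \quad \text{in } W_\loc^{m,2}(\R^n \setminus \{0\}) \text{ as } r \to 0,
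\end{equation}
and
\begin{equation} \label{eqn:decay}
\int_{B_{2s} \setminus B_s} H(v) \, dx \le \frac{C}{s^2} \quad (s \ge 1), \qquad \int_{\R^n} H(v) \, dx < \infty.
\end{equation}
\end{lemma}

\begin{proof}
Choose a point where $v$ is differentiable with a non-zero differential. Move it to $\infty$ by a rotation of $\Ss^n$, and move its image to $p$ by an element of $G$. The map $\tau v(Qx)$ then has the tail $(p, \tau YQ)$. These operations preserve the energy. They preserve the class because the groups are connected.

Composing \eqref{eqn:differentiable} with $\iota$ gives \eqref{eqn:tail}. The first bound in \eqref{eqn:decay} follows by scaling, and the second follows from the first and \eqref{eqn:Hardy}.
\end{proof}

\subsection{The influence of the metric}

In normal coordinates we have $g = \delta + \Theta + O(|x|^3)$. Here $\Theta$ is homogeneous and quadratic in $x$, and it is linear in the curvature tensor at the centre. Let $q(w)$ be the derivative at $t = 0$ of the density of $\int |D^m w|^2$ for the metric $\delta + t\Theta$.

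\begin{lemma} \label{lem:metric}
Near the centre of a chart with $g(0) = \delta$, we have $|e(w) - e_0(w)| \le C|x| H(w)$. In normal coordinates,
\[
|e(w) - e_0(w)| + |q(w)| \le C|x|^2 H(w), \qquad \int_{rU} q(w) \, dx = r^2 \int_U q(w(r\,\cdot)) \, dx.
\]
If, in addition, $c_k = 0$ for $k < m$, then $|e(w) - e_0(w) - q(w)| \le C|x|^3 H(w)$.
\end{lemma}

\begin{proof}
The number $r^n e(w)(rx)$ is the density of $w(r\,\cdot)$ at $x$, formed with the metric $g(r\,\cdot)$ and the coefficients $c_k r^{n-2k}$. For $|x| = 1$, this is a quadratic form in the derivatives of orders $1, \dots, m$. It depends smoothly on these coefficients and on the jet of the metric.

In $C^m(B_2)$ we have $g(r\,\cdot) = \delta + O(r)$, and in normal coordinates $g(r\,\cdot) = \delta + r^2\Theta + O(r^3)$. Furthermore, $r^{n-2k} \le r^2$ for $k < m$ and $r \le 1$. Taylor's theorem now gives the inequalities. The identity for $q$ and the bound for it follow in the same way from the homogeneity of $\Theta$.
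\end{proof}

\section{Localisation}

Maps in $W^{m,2}$ need not be continuous, so an ordinary cut-off may leave the tubular neighbourhood of $N$. We first mollify with a variable radius. This device is due to Schoen and Uhlenbeck \cite{ScU} and is used for the present energy in \cite{HJL}. We need a version with a linear estimate.

\begin{lemma} \label{lem:localisation}
Let $U \subset \R^n$ be an open ball or annulus, let $U' \subset U$ be compact, and let $\Lambda > 0$. There exist $\eps_1, C > 0$ such that the following holds. Let $\gamma \in C^\infty(\overline{U};N)$ with $\|\gamma\|_{C^m} \le \Lambda$, and let $u \in W^{m,2}(U;N)$ with $\|u - \gamma\|_{W^{m,2}} \le \eps_1$. Then $u$ can be deformed continuously in $W^{m,2}(U;N)$, without change near $\partial U$, into a map $\tilde u$ with
\[
\tilde u = \gamma \text{ in } U', \qquad \|\tilde u - \gamma\|_{W^{m,2}} \le C\|u - \gamma\|_{W^{m,2}}.
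\]
If $u = \gamma$ in $U \cap \{x_n < 0\}$, then this remains true during the deformation.
\end{lemma}

\begin{proof}
Choose $\eta, \zeta \in C_0^\infty(U;[0,1])$ with $\eta = 1$ on $U'$ and $\zeta = 1$ on $\supp \eta$. Choose a mollifier $\omega \ge 0$ with integral $1$ and with support in $B_1 \cap \{z_n < 0\}$. Set $\varphi = u - \gamma$ and
\[
\varphi_t(x) = \int \omega(z) \varphi(x + t\zeta(x) z) \, dz, \qquad 0 \le t \le \sigma.
\]
For small $\sigma$, the maps $x \mapsto x + t\zeta(x) z$ are diffeomorphisms of $U$ with uniform bounds. Hence $t \mapsto \varphi_t$ is continuous in $W^{m,2}$ and $\|\varphi_t\|_{W^{m,2}} \le C\|\varphi\|_{W^{m,2}}$.

Compare $\gamma(x) + \varphi_t(x)$ with $u(y) \in N$ and average over $y \in B_{t\zeta(x)}(x)$. The Poincar\'e inequality gives
\[
\dist(\gamma + \varphi_t, N) \le C\Lambda\sigma + C\|\nabla \varphi\|_{L^n(U)}.
\]
On $\supp \eta$ we also have $|\varphi_\sigma| \le C\sigma^{-n/2} \|\varphi\|_{L^2}$. We choose first $\sigma$ and then $\eps_1$ small. Then the maps $\gamma + \varphi_t$ for $0 \le t \le \sigma$, followed by $\gamma + (1 - s\eta)\varphi_\sigma$ for $0 \le s \le 1$, take values in the tubular neighbourhood. Their compositions with $\Pi$ form the deformation. The last statement holds by the choice of $\omega$.

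It remains to note that
\[
\|\Pi(\gamma + \psi) - \Pi(\gamma)\|_{W^{m,2}} \le C\|\psi\|_{W^{m,2}} \quad \text{if } \|\psi\|_{W^{m,2}} \le 1.
\]
Indeed, each term produced by the chain rule is bounded by $C|\psi|$ or by a product $C|\nabla^{k_1} \psi| \cdots |\nabla^{k_i} \psi|$ with $k_1, \dots, k_i \ge 1$ and $k_1 + \dots + k_i \le m$. The products are estimated in $L^2$ by the Sobolev and H\"older inequalities. Together with dominated convergence, the same bounds show that composition with $\Pi$ is continuous in $W^{m,2}$.
\end{proof}

As a first application, we detach a concentrating part from a sequence.

\begin{lemma} \label{lem:splitting}
Let $u_j$ be admissible maps of bounded energy. Suppose that $x_0 \in M$ satisfies $\liminf_j \int_{B_r(x_0)} |\nabla u_j|^n \ge \eps_0$ for all $r > 0$. Then, along a subsequence, there exist admissible maps $u_j'$ and maps $v_j \in W^{m,2}(\Ss^n;N)$ with
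\[
[u_j] = [u_j'] + [v_j], \qquad E(u_j') + E_*(v_j) \le E(u_j) + o(1), \qquad E_*(v_j) \ge c_0.
\]
Moreover, $u_j' = u_j$ outside balls about $x_0$ whose radii tend to $0$.
\end{lemma}

\begin{proof}
Use an oriented chart centred at $x_0$ with $g(0) = \delta$. If $x_0 \in \partial M$, we arrange that $M$ corresponds to $\{x_n \ge 0\}$. We may assume that the measures $\mu_j = \sum_{k=1}^m |\nabla^k u_j|^{n/k} \, dx$ converge weakly to a finite measure $\mu$. As $\mu(\overline{B}_{4r} \setminus B_r) \to 0$ for $r \to 0$, we can let $r_j \to 0$ so slowly that
\[
\mu_j(B_{4r_j} \setminus B_{r_j}) \to 0, \qquad \int_{B_{r_j}} |\nabla u_j|^n \, dx \ge \frac{\eps_0}{2}.
\]

We dilate the chart so that $B_{r_j}$ becomes $B_1$, and we set $U = B_4 \setminus \overline{B}_1$. The Poincar\'e inequality gives $\|u_j - \gamma_j\|_{W^{m,2}(U)} \to 0$. Here $\gamma_j$ is a suitable constant in $N$ if $x_0$ is an interior point, and $\gamma_j = f$ otherwise. In both cases, $\|\gamma_j - p_j\|_{C^m(\overline{B}_4)} \to 0$ for $p_j = \gamma_j(0)$. Lemma \ref{lem:localisation} deforms $u_j$ into an admissible map $w_j$ with $w_j = \gamma_j$ in $\overline{B}_3 \setminus B_2$ and $\|w_j - \gamma_j\|_{W^{m,2}(U)} \to 0$.

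Let $u_j' = \gamma_j$ in $B_2$ and $u_j' = w_j$ elsewhere. Choose $\eta \in C_0^\infty(B_3;[0,1])$ with $\eta = 1$ in $B_{5/2}$. Let $v_j = w_j$ in $B_2$, let $v_j = \Pi(p_j + \eta(\gamma_j - p_j))$ in $B_3 \setminus B_2$, and let $v_j = p_j$ elsewhere. The identity for the classes follows from (T1) and (T3), and $E_*(v_j) \ge c_0$ follows from \eqref{eqn:gap}.

We return to the original scale. The energy of $u_j'$ in $B_{4r_j}$ tends to $0$, and $u_j' = u_j$ outside this ball. By Lemma \ref{lem:metric}, inequality \eqref{eqn:Hardy}, and the smoothness of $f$,
\[
E_*(v_j) = \int_{B_{r_j}} e_0(u_j) \, dx + o(1) = \int_{B_{r_j} \cap M} e(u_j) \, dx + o(1).
\]
The energy inequality follows.
\end{proof}

\section{Proofs of the main results}

\subsection{Concentration-compactness}

\begin{proposition} \label{prop:decomposition}
Let $u_j$ be admissible maps with $E(u_j) \to \Lambda < \infty$. Then there exist an admissible map $u$ and maps $v^{(1)}, \dots, v^{(J)} \in W^{m,2}(\Ss^n;N)$, where $J \ge 0$, such that along a subsequence,
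\[
[u_j] = [u] + \sum_{i=1}^J [v^{(i)}], \qquad E(u) + \sum_{i=1}^J E_*(v^{(i)}) \le \Lambda.
\]
\end{proposition}

\begin{proof}
We pass to subsequences without further comment.

\step{1}{an alternative} Suppose that $u_j \rightharpoonup u$ and that the measures $|\nabla u_j|^n \, d\mathrm{vol}_g$ converge weakly to $\nu$. If $\nu$ has no atom of mass at least $\eps_0$, then (T2) applies by the compactness of $M$. In this case the statement holds with $J = 0$. Otherwise, Lemma \ref{lem:splitting} applies at such an atom.

\step{2}{the case $M = \Ss^n$ and $E = E_*$} We use induction on the integer part of $\Lambda/c_0$. If $\int |\nabla u_j|^n \le \eps_0$, then $[u_j] = 0$, and a constant map $u$ will do. This includes the case $\Lambda < c_0$. Otherwise, we translate and dilate $u_j$ so that
\[
\sup_{x \in \R^n} \int_{B_1(x)} |\nabla u_j|^n \, dy = \int_{B_1(0)} |\nabla u_j|^n \, dy = \frac{\eps_0}{2}.
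\]
If the second case of Step 1 occurs, then the atom is at $\infty$. Thus $u_j' = u_j$ in $B_1(0)$, and $E_*(u_j') \ge c_0$ by \eqref{eqn:gap}. We also have $E_*(v_j) \ge c_0$. Hence both sequences have limiting energy at most $\Lambda - c_0$, and the induction hypothesis applies to both.

\step{3}{the general case} We use the same induction. The second case of Step 1 requires $\Lambda \ge c_0$, and it gives $\lim E(u_j') \le \Lambda - c_0$. We apply the induction hypothesis to $u_j'$ and Step 2 to $v_j$.
\end{proof}

\subsection{Attraction}

The next result is the main ingredient of the existence theorems. The two maps in it need not be critical points.

\begin{proposition} \label{prop:attraction}
If $u$ is admissible and $v \in W^{m,2}(\Ss^n;N)$, then
\[
\E([u] + [v]) \le E(u) + E_*(v).
\]
The inequality is strict if neither $u$ nor $v$ is constant.
\end{proposition}

\begin{proof}
We may assume that $v$ is not constant. Choose an interior point $x_0$ where $u$ is differentiable, with value $p$ and differential $X$. If $u$ is not constant, we choose it such that $X \ne 0$. We use oriented normal coordinates at $x_0$. By Lemma \ref{lem:tail}, we may assume that $v$ has a tail $(p,Y)$ with $Y \ne 0$. If $X \ne 0$, then Lemma \ref{lem:rotation} in the appendix allows us to assume that
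\begin{equation} \label{eqn:sign}
\scp{X}{Y} = \tr(X^T Y) > 0.
\end{equation}

Fix $\chi \in C_0^\infty(B_2;[0,1])$ with $\chi = 1$ in $B_1$. For $L \ge 2$, define
\begin{equation} \label{eqn:neck}
\psi(x) = \chi(x/L) K_Y(x) + (1 - \chi(Lx)) Xx, \qquad V = B_{4L} \setminus \overline{B}_{1/(4L)}.
\end{equation}
Then $\psi$ takes values in $T_pN$. It equals $K_Y$ for $|x| \le 1/L$ and $Xx$ for $|x| \ge 2L$. In the following, $L$ is fixed and $r \to 0$.

\step{1}{we construct a competitor} Set $u^r(x) = u(rx)$ and $v^r(x) = v(x/r)$. As $D\Pi(p)$ is the identity on $T_pN$, it follows from \eqref{eqn:differentiable} that
\[
\|u^r - \Pi(p + rXx)\|_{W^{m,2}(B_{4L})} = o(r).
\]
Lemma \ref{lem:localisation} deforms $u^r$ inside $B_{4L}$ into a map $\tilde u^r$ with
\[
\tilde u^r = \Pi(p + rXx) \text{ in } B_{3L}, \qquad (\tilde u^r - p)/r \to Xx \text{ in } W^{m,2}(B_{4L}).
\]
We apply the same argument to $v^r \circ \iota$. This deforms $v^r$ outside $B_{1/(4L)}$ into a map $\tilde v^r$ with
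\[
\tilde v^r = \Pi(p + rK_Y) \text{ outside } B_{1/(3L)}, \qquad (\tilde v^r - p)/r \to K_Y \text{ in } W^{m,2}(V).
\]

Now define
\[
w^r = \begin{cases}
\tilde v^r & \text{if } |x| \le 1/L, \\
\Pi(p + r\psi) & \text{if } 1/L < |x| < 2L, \\
\tilde u^r & \text{if } 2L \le |x| < 4L.
\end{cases}
\]
The pieces match, because $w^r = \Pi(p + r\psi)$ throughout $B_{3L} \setminus B_{1/(3L)}$. Furthermore,
\begin{equation} \label{eqn:neck_limit}
(w^r - p)/r \to \psi \quad \text{in } W^{m,2}(V).
\end{equation}
Let $w(x) = w^r(x/r)$ in $B_{4Lr}$ and $w = u$ in the rest of $M$. Then $w$ is admissible, and $[w] = [u] + [v]$ by (T1) and (T3).

\step{2}{we estimate its energy} The region outside $B_{4Lr}$ contributes at most $E(u)$. By Lemma \ref{lem:metric} and \eqref{eqn:neck_limit},
\[
\int_{rV} e(w) \, dx = r^2 \int_V e_0(\psi) \, dx + o(r^2).
\]
In $B_{r/(4L)}$, we have $w(x) = v(x/r^2)$. Hence Lemma \ref{lem:metric} gives
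\[
\int_{B_{r/(4L)}} e(w) \, dx \le \int_{B_{1/(4L)}} e_0(v^r) \, dx + \frac{Cr^2}{L^2} \int_{\R^n} H(v) \, dx.
\]
The last integral is finite by \eqref{eqn:decay}. By \eqref{eqn:tail},
\[
\int_{B_{1/(4L)}} e_0(v^r) \, dx \le E_*(v) - \int_V e_0(v^r) \, dx = E_*(v) - r^2 \int_V e_0(K_Y) \, dx + o(r^2).
\]
We add these estimates and use Lemma \ref{lem:neck} in the appendix. This gives
\[
E(w) \le E(u) + E_*(v) - r^2 \left(2\kappa \scp{X}{Y} - \frac{C}{L^2}\right) + o(r^2),
\]
with $\kappa > 0$ and with $C$ independent of $L$ and $r$. The weak inequality follows as $r \to 0$. If \eqref{eqn:sign} holds, we choose first $L$ large and then $r$ small to obtain the strict one.
\end{proof}

Applied to $M = \Ss^n$ and $E = E_*$, the proposition shows in particular that
\begin{equation} \label{eqn:subadditive}
\E_*(\beta + \beta') \le \E_*(\beta) + \E_*(\beta').
\end{equation}

From now on, $E$ is the functional of the introduction again. It remains to consider a bubble on a constant background.

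\begin{proposition} \label{prop:curvature}
Suppose that $M$ is closed and that $\Scal(x_0) > 0$ for some $x_0 \in M$. If $v \in W^{m,2}(\Ss^n;N)$ is not constant, then $\E(0 + [v]) < E_*(v)$.
\end{proposition}

\begin{proof}
Use oriented normal coordinates in a ball $B_{4\rho}$ about $x_0$, and set
\begin{equation} \label{eqn:Gamma}
\Gamma(Y) = \int_{B_2 \setminus B_1} q(K_Y) \, dx.
\end{equation}
By Lemma \ref{lem:tail} and Lemma \ref{lem:curvature} in the appendix, we may assume that $v$ has a tail $(p,Y)$ with $\Gamma(Y) < 0$.

Let $\lambda = 2^{-k}\rho$ with $k \to \infty$, and let $v^\lambda(x) = v(x/\lambda)$. Then
\[
\|v^\lambda \circ \iota - p\|_{W^{m,2}(B_{1/\rho})} = O(\lambda).
\]
Lemma \ref{lem:localisation}, with $\gamma = p$, deforms $v^\lambda$ into a map $w$ with $w = v^\lambda$ in $B_\rho$ and $w = p$ outside $B_{2\rho}$. The energy of $w$ outside $B_\rho$ is $O(\lambda^2)$. Regarded as a map on $M$, it has the class $0 + [v]$. Lemma \ref{lem:metric} gives
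\[
E(w) \le E_*(v) + \lambda^2 \int_{B_{2^k}} q(v) \, dx + C\lambda^3 \int_{B_{2^k}} |x|^3 H(v) \, dx + O(\lambda^2).
\]
By \eqref{eqn:decay}, the second integral is $O(2^k)$, so its contribution is $O(\lambda^2)$. By \eqref{eqn:tail},
\[
\int_{B_{2s} \setminus B_s} q(v) \, dx = \int_{B_2 \setminus B_1} q\bigl(s(v(s\,\cdot) - p)\bigr) \, dx \to \Gamma(Y) \quad \text{as } s \to \infty.
\]
Summing over $s = 1, 2, \dots, 2^{k-1}$, we find that
\[
E(w) \le E_*(v) + k\lambda^2 \bigl(\Gamma(Y) + o(1)\bigr).
\]
The right-hand side is less than $E_*(v)$ for large $k$.
\end{proof}

\subsection{Existence and non-existence of minimisers}

\begin{proof}[Proof of Theorem \ref{thm:entire}]
Let $\beta \ne 0$ and apply Proposition \ref{prop:decomposition} to a minimising sequence. After discarding constant maps and relabelling, we have non-constant maps $v^{(1)}, \dots, v^{(J)}$, where $J \ge 1$, with
\[
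\sum_{i=1}^J [v^{(i)}] = \beta, \qquad \sum_{i=1}^J E_*(v^{(i)}) \le \E_*(\beta).
\]
If $J \ge 2$, then Proposition \ref{prop:attraction} gives $\E_*([v^{(1)}] + [v^{(2)}]) < E_*(v^{(1)}) + E_*(v^{(2)})$. With \eqref{eqn:subadditive}, this leads to $\E_*(\beta) < \E_*(\beta)$. Hence $J = 1$, and $v^{(1)}$ is a minimiser.

The strict inequality follows when we apply Proposition \ref{prop:attraction} to minimisers in $\beta$ and $\beta'$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:closed} and \ref{thm:Dirichlet}]
Apply Proposition \ref{prop:decomposition} to a minimising sequence in $\xi$. Let $v$ be a minimiser of $E_*$ in the class $\sum_i [v^{(i)}]$. By \eqref{eqn:subadditive},
\[
\xi = [u] + [v], \qquad E(u) + E_*(v) \le \E(\xi).
\]
If $v$ is constant, then $u$ is a minimiser in $\xi$.

Suppose that $v$ is not constant. Then Proposition \ref{prop:attraction} forces $u$ to be constant. Under the hypothesis of Theorem \ref{thm:Dirichlet}, this is impossible. If $M$ is closed, it means that $\xi = 0 + [v]$ is spherical and $E_*(v) \le \E(\xi)$. If the scalar curvature is positive somewhere, this contradicts Proposition \ref{prop:curvature}.
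\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non-existence}(i)]
There exist $\lambda_0 > 0$ and closed, oriented hyperbolic $4$-manifolds of arbitrarily large injectivity radius whose first non-zero Laplace eigenvalue is at least $\lambda_0$. Indeed, take the principal congruence covers of a compact arithmetic manifold defined by a quadratic form. The uniform eigenvalue bound for these is a theorem of Burger and Sarnak \cite{BS}.

Let $M$ be one of these manifolds, and suppose that $u$ is a minimiser of degree $d$. By Proposition \ref{prop:attraction},
\begin{equation} \label{eqn:upper}
E(u) \le \E_*(d).
\end{equation}
Set $I = \int_M |\nabla u|^2 > 0$. All constants below depend only on $d$ and $\lambda_0$.

\step{1}{the map is close to a constant outside a few balls} Let $p \in \Ss^4$ be a point nearest to the mean $\bar u$ of $u$. Then $|u - p| \le 2|u - \bar u|$. The eigenvalue bound gives $\lambda_0 \|u - \bar u\|_{L^2}^2 \le I$ and $\lambda_0 I \le E(u)$. Bochner's formula gives $\|\nabla^2 u\|_{L^2}^2 = E(u) + 3I$. Therefore,
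\[
\|u - p\|_{W^{1,2}}^2 \le CI, \qquad \|u - p\|_{W^{2,2}} \le C.
\]
With $\eps$ from Lemma \ref{lem:small_energy} in the appendix, let
\[
\Sigma = \{x \in M : \|u - p\|_{W^{2,2}(B_4(x))} > \eps\}.
\]
That lemma and a covering with bounded overlap give
\begin{equation} \label{eqn:outside}
|u - p| \le \tfrac{1}{2} \text{ in } M \setminus \Sigma, \qquad \|u - p\|_{W^{2,2}(M \setminus \Sigma)}^2 \le CI.
\end{equation}

By choosing a maximal family of disjoint balls $B_4(x_i)$ with $x_i \in \Sigma$, we cover $\Sigma$ by at most $C$ balls $B_R(x_i)$ with $R = 8$. Fix a large integer $T$. As long as two centres have a distance of at most $2(R + T)$, we discard one of them and replace $R$ by $3R + 2T$. In the end, the balls $B_R(x_i)$ still cover $\Sigma$, the balls $B_{R+T}(x_i)$ are disjoint, and $R$ is bounded in terms of $T$, $d$, and $\lambda_0$. We take $M$ with an injectivity radius so large that these balls are embedded.

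\step{2}{we split the map} By \eqref{eqn:outside}, there is $t \in \{R, \dots, R + T - 1\}$ such that $Z = \bigcup_i (B_{t+1}(x_i) \setminus B_t(x_i))$ satisfies
\[
\|u - p\|_{W^{2,2}(Z)}^2 \le CI/T.
\]
Choose $\eta \in C_0^\infty(\bigcup_i B_{t+1}(x_i);[0,1])$ with $\eta = 1$ in the balls $B_t(x_i)$ and $|\nabla \eta| + |\nabla^2 \eta| \le C$. Let $u'$ and $u''$ be the radial projections onto $\Ss^4$ of $p + \eta(u - p)$ and $p + (1 - \eta)(u - p)$, respectively. As $|\nabla u|^2 \le |\Delta u|$ for maps into the unit sphere, we obtain
\[
E(u') + E(u'') \le E(u) + \frac{CI}{T}, \qquad \int_M \bigl(|\nabla u'|^2 + |\nabla u''|^2\bigr) \ge I - \frac{CI}{T}.
\]
By \eqref{eqn:outside}, the map $u'$ is homotopic to $u$.

\step{3}{conclusion} In dimension $4$, the Paneitz form
\[
\int \left(|\Delta w|^2 + \tfrac{2}{3} \Scal |\nabla w|^2 - 2\operatorname{Ric}(\nabla w, \nabla w)\right)
\]
is conformally invariant for compactly supported $w$ \cite{Pan}. For a hyperbolic metric, it equals $\int (|\Delta w|^2 - 2|\nabla w|^2)$. The function $u' - p$ is supported in disjoint balls, each conformal to a Euclidean ball, and the degrees in these balls add up to $d$. Hence \eqref{eqn:subadditive} gives
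\[
E(u') \ge \E_*(d) + 2\int_M |\nabla u'|^2.
\]
Moreover, $E(u'') \ge \lambda_0 \int_M |\nabla u''|^2$. It follows that
\[
E(u) \ge \E_*(d) + \left(\min\{2, \lambda_0\} - \frac{C}{T}\right) I.
\]
For large $T$, this contradicts \eqref{eqn:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:non-existence}(ii)]
Every class has the form $\xi = [f] + \beta$. If $u$ is a minimiser in $\xi$, then $E(u) \le \E_*(\beta)$ by Proposition \ref{prop:attraction}. The constant extension $v$ of $u$ to $\R^n$ therefore minimises $E_*$ in $\beta$. In particular, it is weakly polyharmonic.

Weakly polyharmonic maps in $W_\loc^{m,2}(\R^{2m};N)$ are smooth \cite{GS}. The Euler--Lagrange equation $D\Pi(v) \Delta^m v = 0$ may thus be written as
\[
\Delta^m v = \Delta^m(\Pi(v)) - D\Pi(v) \Delta^m v.
\]
The orbit $N$ is real analytic, so the right-hand side is an analytic function of $v$ and its derivatives of order less than $2m$. Smooth solutions of analytic elliptic systems are analytic \cite{Mor}. Since $v$ is constant on an open set, it is constant.
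\end{proof}

\appendix

\section{Technical Lemmas}

We collect the computations that determine the signs of the interactions, followed by an estimate for biharmonic maps of small energy.

\begin{lemma} \label{lem:rotation}
If $X, Y \colon \R^n \to T_pN$ are non-zero linear maps, then there exist $\tau \in G_p$ and $Q \in \SO(n)$ with $\scp{X}{\tau YQ} > 0$.
\end{lemma}

\begin{proof}
By irreducibility, the images of the maps $\tau Y$ span $T_pN$. Hence $X^T \tau Y \ne 0$ for some $\tau$. Write
\[
X^T \tau Y = Q_1 \operatorname{diag}(s_1, \dots, s_{n-1}, \pm s_n) Q_2
\]
with $Q_1, Q_2 \in \SO(n)$ and $s_1 \ge \dots \ge s_n \ge 0$. For $Q = Q_2^{-1} Q_1^{-1}$, we have $\scp{X}{\tau YQ} \ge s_1 + \dots + s_{n-1} - s_n$. As $n \ge 3$, this is at least $s_1 > 0$.
\end{proof}

\begin{lemma} \label{lem:neck}
Let $\kappa > 0$ be the constant with $(-\Delta)^m \log(1/|x|) = \kappa \delta_0$ in $\R^n$. For $\psi$ and $V$ as in \eqref{eqn:neck},
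\[
\int_V \bigl(e_0(\psi) - e_0(K_Y)\bigr) \, dx \le -2\kappa \scp{X}{Y} + \frac{C}{L^2},
\]
where $C$ is independent of $L$.
\end{lemma}

\begin{proof}
Set $\varphi(x) = \chi(Lx) Xx$. Since $m \ge 2$, we have $D^m(Xx) = 0$. Thus $D^m \psi = D^m K_Y - D^m \varphi$ for $|x| \le L$, and $D^m \psi = D^m(\chi(x/L) K_Y)$ for $|x| \ge L$. By scaling,
\[
\int_{\R^n} |D^m \varphi|^2 \, dx + \int_{\R^n \setminus B_L} |D^m \psi|^2 \, dx = \frac{C}{L^2}.
\]
The function $D^m \varphi$ is supported in $\{1/L \le |x| \le 2/L\} \subset V \cap B_L$. Let $e_1, \dots, e_n$ be the standard basis. As $K_Y = \sum_i Ye_i \, \partial_i \log |x|$, integration by parts gives
\[
\begin{split}
\int_V D^m K_Y \cdot D^m \varphi \, dx & = \int_{\R^n} K_Y \cdot (-\Delta)^m \varphi \, dx \\
& = \sum_i Ye_i \cdot \int_{\R^n} \log\frac{1}{|x|} \, (-\Delta)^m \partial_i \varphi \, dx = \kappa \scp{X}{Y}.
\end{split}
\]
The claim follows when we expand the square.
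\end{proof}

\begin{lemma} \label{lem:curvature}
Let $\Gamma$ be defined by \eqref{eqn:Gamma}. There is $c > 0$, depending only on $m$, such that the mean of $\Gamma(YQ)$ over $Q \in \SO(n)$ is $-c|Y|^2 \Scal(x_0)$.
\end{lemma}

\begin{proof}
The number $\Gamma(Y)$ is obtained by applying one quadratic form on $\R^n$ to each row of $Y$ and summing. The mean is therefore $|Y|^2$ times the mean of this form over the unit sphere. The latter is a linear, $\mathrm{O}(n)$-invariant function of the curvature tensor. So we may replace the tensor by its average over $\mathrm{O}(n)$, which has constant sectional curvature $\Scal(x_0)/(n(n-1))$.

Write $x = t\omega$ with $|\omega| = 1$, and let $\phi = \omega_1/t$. Let $\Phi(\eps)$ be the energy of $\phi$ in $B_2 \setminus B_1$ for the metric $dt^2 + s(t)^2 d\omega^2$ of constant curvature $\eps$, where $s(t) = t - \eps t^3/6 + O(\eps^2)$. We have to show that $\Phi'(0) < 0$.

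On functions of the form $a(t)\omega_1$, the Laplacian of this metric satisfies
\[
-\Delta_\eps = -\Delta_0 + \frac{(n-1)\eps}{3} (t\partial_t + 1) + O(\eps^2).
\]
Furthermore,
\[
-\Delta_0(t^{-a}\omega_1) = (a+1)(n-1-a) t^{-a-2} \omega_1.
\]
Hence $(-\Delta_0)^j \phi = b_j t^{-2j-1} \omega_1$, with $b_j > 0$ for $j < m$ and $b_m = 0$. The operator $t\partial_t + 1$ multiplies this function by $-2j$. Summing over $j = 0, \dots, m - 1$, we obtain
\[
(-\Delta_\eps)^m \phi = -\eps \frac{(n-1)m(m-1)}{3} b_{m-1} t^{1-n} \omega_1 + O(\eps^2).
\]

Green's formula gives
\[
\Phi(\eps) = \int_{B_2 \setminus B_1} \phi \, (-\Delta_\eps)^m \phi \, d\mathrm{vol}_\eps + \Psi(2,\eps) - \Psi(1,\eps),
\]
where $\Psi(t,\eps)$ is an integral over $\partial B_t$. By scaling, $\Psi(t,\eps) = t^{-2} \Psi(1,\eps t^2)$. Thus the boundary terms cancel in the derivative at $\eps = 0$, and
\[
\Phi'(0) = -\frac{(n-1)m(m-1)}{3} \, b_{m-1} \log 2 \int_{\Ss^{n-1}} \omega_1^2 \, d\omega < 0. \qedhere
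\]
\end{proof}

The last lemma is a variant of the small energy estimates for biharmonic maps (see \cite{CWY}). We include a proof, since we need it for a hyperbolic domain and with first derivatives on the right-hand side.

\begin{lemma} \label{lem:small_energy}
There exist $\eps, C > 0$ with the following property. Let $B_4$ be a ball of radius $4$ in hyperbolic $4$-space. If $u \in W^{2,2}(B_4;\Ss^4)$ is weakly biharmonic and $\|u - p\|_{W^{2,2}(B_4)} \le \eps$ for some $p \in \Ss^4$, then
\[
|u - p| \le \tfrac{1}{2} \text{ in } B_1, \qquad \|\nabla^2 u\|_{L^2(B_1)} \le C\|\nabla u\|_{L^2(B_4)}.
\]
\end{lemma}

\begin{proof}
Set $F = u \wedge \Delta u = \div(u \wedge \nabla u)$. Then $|\Delta u|^2 = |F|^2 + |\nabla u|^4$. The variations $e^{t\Omega} u$, for skew-symmetric matrix valued test functions $\Omega$, give
\[
\Delta F = 2\div(\nabla u \wedge \Delta u).
\]
Consider any ball $B_r = B_r(x) \subset B_4$ with $r \le 1$. Let $F_1 \in W_0^{1,4/3}(B_r)$ solve this equation, so that $F_2 = F - F_1$ is harmonic. As $\|\nabla u\|_{L^4} \le C\eps$, we have
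\[
\|F_1\|_{L^2(B_r)} \le C\|\nabla u \wedge \Delta u\|_{L^{4/3}(B_r)} \le C\eps \|\Delta u\|_{L^2(B_r)}.
\]

For $\theta \le \frac{1}{2}$, comparison of $F$ and of $u$ with harmonic functions gives
\begin{align*}
\|\Delta u\|_{L^2(B_{\theta r})} & \le C(\theta^2 + \eps) \|\Delta u\|_{L^2(B_r)} + C\eps \|\nabla u\|_{L^4(B_r)}, \\
\|\nabla u\|_{L^4(B_{\theta r})} & \le C\theta \|\nabla u\|_{L^4(B_r)} + C\|\Delta u\|_{L^2(B_r)}.
\end{align*}
Choose $\theta$, then $\sigma$, and then $\eps$ small. The quantity $\|\Delta u\|_{L^2(B_r)} + \sigma \|\nabla u\|_{L^4(B_r)}$ is then at least halved when $r$ is replaced by $\theta r$. Morrey's lemma bounds a H\"older norm of $u - p$ in $B_1$ by $C\eps$. This proves the first inequality.

Since $F_2$ is harmonic and $F = \div(u \wedge \nabla u)$,
\[
\|F_2\|_{L^2(B_{r/2})} \le \frac{C}{r} \|F_2\|_{H^{-1}(B_r)} \le C\|F_1\|_{L^2(B_r)} + \frac{C}{r} \|\nabla u\|_{L^2(B_r)}.
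\]
The Sobolev inequality gives $\|\nabla u\|_{L^4(B_r)}^2 \le C\eps (\|\nabla^2 u\|_{L^2(B_r)} + r^{-1} \|\nabla u\|_{L^2(B_r)})$. With the interior estimate for the Laplacian, we conclude that
\[
\|\nabla^2 u\|_{L^2(B_{r/4})} \le C\eps \|\nabla^2 u\|_{L^2(B_r)} + \frac{C}{r} \|\nabla u\|_{L^2(B_r)}.
\]
Let $S$ be the supremum of $r\|\nabla^2 u\|_{L^2(B_r(x))}$ over all balls with $B_{8r}(x) \subset B_4$. Cover such a ball by a bounded number of balls $B_{r/8}(y)$ with $y \in B_r(x)$, and apply the last inequality in $B_{r/2}(y)$. This gives $S \le C\eps S + C\|\nabla u\|_{L^2(B_4)}$. As $S < \infty$, the second inequality follows for small $\eps$.
\end{proof}

\end{document}
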